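# Computing (ℓ,…,ℓ)-isogenies in time sublinear in ℓ, in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a principally polarized abelian variety of fixed dimension $g$, given in theta coordinates. Let $K\simeq(\mathbb Z/\ell)^g$ be an isotropic subgroup given by generators, with $\ell$ odd. For $g\ge2$ and prime $\ell$, the best known algorithms for computing $A\to A/K$ take on the order of $\ell^g$ field operations. We give a deterministic algorithm that takes $O(\ell)$ operations for every $g$. Over finite fields we lower the dependence on $\ell$ to $\ell^{1-1/(4g+2)+\varepsilon}$.

## 1. Introduction

Let $n$ be divisible by $4$, let $\ell\ge3$ be prime to $n$, and let $k$ be a field whose characteristic does not divide $n\ell$. The choice $n=4$ allows every odd $\ell$.

**The isogeny problem.** The input, with all coordinates in $k$, consists of:

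- a level-$n$ theta null point of a principally polarized abelian variety $A$ of dimension $g$;
- the theta coordinates of a basis $P_1,\dots,P_g$ of a subgroup $K\simeq(\mathbb Z/\ell)^g$ that is isotropic for the Weil pairing on $A[\ell]$;
- the theta coordinates of a point $x\in A$.

The output is a level-$n$ theta null point of $B=A/K$, with its induced principal polarization, and the theta coordinates of the image of $x$ under $f:A\to B$.

### Previous results

For $g=1$, Vélu's formulas cost $O(\ell)$ operations. Bernstein, De Feo, Leroux and Smith [BDLS] reduced this to $\tilde O(\sqrt\ell)$.

For general $g$, Lubicz and Robert [LR12] compute $B$ and $f(x)$ in level $\ell n$. Their compressed coordinates are cheap, but the full coordinates cost $O(\ell^g)$ additions. Their return to level $n$ uses the full coordinates and yields an $\ell^2$-isogeny.

Cosset and Robert [CR] solved the problem as stated above. Their cost is $\tilde O(\ell^g)$ when $\ell$ is a sum of two squares and $\tilde O(\ell^{2g})$ otherwise; see also [LR15]. Couveignes and Ezome [CE] obtained a cost quasi-linear in $\ell^g$ for Jacobians.

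The best general bound I know is that of Lubicz and Robert [LR23]: **$(n\ell)^g$ operations, up to a logarithmic factor**. Later work optimizes this method for $g=2$ [YOOKN] or removes the coprimality assumption [DL], without lowering the exponent. Robert's polylogarithmic evaluation [R22] requires images of torsion points under $f$, so it starts from a solution of the problem above.

### New results

Fix a representation $\ell=a_1^2+\dots+a_r^2$ with positive integers $a_u$ and $r\le4$. Put
$$w=\ell/\gcd(a_1,\dots,a_r),\qquad\text{so that }\sqrt\ell\le w\le\ell .$$

**Theorem 1.** *The isogeny problem can be solved deterministically with $n^{O(g)}\,w\le n^{O(g)}\,\ell$ arithmetic operations and zero tests in $k$, storing $n^{O(g)}$ field elements. The implied constants are absolute.*

**Theorem 2.** *Fix $g$, $n$ and $\varepsilon>0$. For $k=\mathbb F_q$, the isogeny problem can be solved deterministically with*
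$$O\big(w^{\,1-\frac1{rg+2}+\varepsilon}(\log q)^{1+o(1)}\big)$$
*bit operations.*

Neither theorem assumes that the input is generic. For prime $\ell$, the exponents of $\ell$ compare as follows, omitting $\varepsilon$.

| Dimension | Previous | Theorem 1 | Theorem 2, all $\ell$ | Theorem 2, $\ell\equiv1 \bmod 4$ |
|---|---|---|---|---|
| $2$ | $2$ | $1$ | $9/10$ | $5/6$ |
| $3$ | $3$ | $1$ | $13/14$ | $7/8$ |
| $g\ge2$ | $g$ | $1$ | $1-\frac1{4g+2}$ | $1-\frac1{2g+2}$ |

To my knowledge, these are the first general algorithms for prime $\ell$ and $g\ge2$ whose cost is $o(\#K)$. For $\ell=\ell_0^2$, the degree for which [LR12] returns to level $n$, one can take $r=1$ and $w=\ell_0$. Theorem 1 then costs $O(\ell_0)$ in place of $O(\ell_0^g)$.

Finding the $a_u$ does not affect the table. Two squares are found by direct search in time $\ell^{1/2+o(1)}$. Three squares are found in time $\ell^{3/4+o(1)}$ by testing each $\ell-a_1^2$ with Pollard–Strassen factoring. If $\ell\equiv7\bmod 8$, apply this to $\ell-1$.

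**Scope.** Costs are counted in a field containing the coordinates of the $P_j$. If $K$ is rational over a much smaller field, methods that work from equations for $K$ may be faster. For $g=1$, [BDLS] remains faster. The algorithms use vectors of length $n^{rg}$, and I make no claim about the practical crossover point.

### The idea

The formula of [LR23] expresses the theta coordinates of $f(x)$ as a $g$-fold sum, over $K$, of theta coordinates on $A^r$. We show that summing over just *one* generator of $K$ already gives the theta coordinates of another abelian variety, of the same dimension and level. Over $\mathbb C$ the reason is simple: averaging a theta series over a cyclic group of real translations restricts it to a sublattice, which gives another theta series.

The inner sums therefore satisfy Riemann's relations. We compute only $O(g^2)$ of them directly and obtain the others that we need by differential additions on the new variety. A sum of $\ell^g$ terms becomes $O(g^3)$ sums of at most $\ell$ terms.

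Several ingredients are known.

- Differential additions and normalized lifts come from [LR12]; for three-way additions see [LR16].
- The "nets" below are a form of Breen's cubical structures [Br], used algorithmically by Stange [St] and Robert [R24].
- The correspondence in Section 4 is a cyclic version of the modular correspondence of [FLR], analogous to Kneser's neighbouring lattices.
- Section 6 follows the baby-step giant-step principle of [BDLS].

The new ingredients are Theorem 8, its recursive use, and Proposition 9. We reprove the other facts in the exact form required, including all nonvanishing statements.

## 2. Marked varieties and nets

All geometry takes place over $\bar k$. We use the basic theory of theta groups and descent from [M66, §1] and [M70, §23].

Line bundles are *rigidified*: they come with a nonzero vector $1_L$ in the fibre at the origin. Isomorphic rigidified bundles on an abelian variety have a unique isomorphism respecting these vectors. We call it *canonical*. By uniqueness, canonical isomorphisms are compatible with tensor products and with pullback by homomorphisms.

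The theta group $G(L)$ consists of the fibrewise linear automorphisms of $L$ that cover translations. It is a central extension of $K(L)=\ker\phi_L$ by $\bar k^*$, with commutator pairing $\omega_L$. An element is determined by its value on $1_L$. An element $\gamma$ above $P$ acts on sections by $(\gamma s)(y)=\gamma(s(y-P))$.

If $L$ is symmetric, let $\iota$ be its involution that covers $[-1]$ and fixes $1_L$. An element $\gamma\in G(L)$ is *symmetric* if $\iota\gamma\iota=\gamma^{-1}$. The bundle is *totally symmetric* if $\iota$ is the identity on the fibres over the $2$-torsion.

Put $Z_d=(\mathbb Z/n)^d$, and let $L$ be symmetric on an abelian variety $X$ of dimension $d$. Call a family of sections $(s_i)_{i\in Z_d}$ **standard** if, for every $h\in Z_d$ and every character $\psi$ of $Z_d$, there are symmetric elements $S_h,C_\psi\in G(L)$ above points of $X[n]$ such that
$$S_hs_i=s_{i+h},\qquad C_\psi s_i=\psi(i)s_i .$$

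A **marked variety** is a triple $(X,L,\theta)$ where $L$ is ample and totally symmetric, $K(L)=X[n]$, and $\theta=(\theta_i)$ is a standard basis of $H^0(X,L)$. Equivalently, $\theta$ is the canonical basis of a symmetric theta structure of level $n$. It embeds $X$ in projective space, and the image of $0$ is the theta null point. A product of marked varieties is marked by the tensor product of the bases.

### Nets

Let $L$ be symmetric, and let $\Lambda$ be a free abelian group with a finite basis $(e_i)$. Each $m=\sum m_ie_i$ gives a homomorphism $\mathrm{ev}_m:\operatorname{Hom}(\Lambda,X)\to X$. Put $L[m]=\mathrm{ev}_m^*L$. The theorem of the cube gives
$$L[m]\simeq\bigotimes_iL[e_i]^{m_i^2}\otimes\bigotimes_{i<j}\big(L[e_i+e_j]\otimes L[e_i]^{-1}\otimes L[e_j]^{-1}\big)^{m_im_j}.\tag{1}$$

A *relation* is a finite formal sum $\rho=\sum_m c_m[m]$, with $c_m\in\mathbb Z$, such that $\sum c_m\,m\otimes m=0$. Formula (1) corresponds to a relation expressing $[m]$ in terms of the $[e_i]$ and the $[e_i+e_j]$ with $i<j$. These relations generate all relations, because the tensor squares of the $e_i$ and $e_i+e_j$ are linearly independent.

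Hence $\bigotimes L[m]^{c_m}$ is canonically trivial for every relation $\rho$. Let $1_\rho$ be its canonical nowhere vanishing section. It is multiplicative in $\rho$.

**Definition.** A **net** of $(X,L)$ over a homomorphism $p:\Lambda\to X(\bar k)$ is a family of nonzero vectors $\nu(m)\in L_{p(m)}$ such that
$$\bigotimes_m\nu(m)^{c_m}=1_\rho(p)\quad\text{for every relation }\rho=\sum c_m[m].$$

Nets have the following properties.

**(N1)** We have $\nu(0)=1_L$ and $\nu(-m)=\iota\nu(m)$. These are the relations $[0]$ and $[-m]-[m]$.

**(N2)** Given $p$, the values $\nu(e_i)$ and $\nu(e_i+e_j)$ for $i<j$ can be chosen freely, and they determine $\nu$ by (1). Thus the nets over $p$ are exactly the multiples of any one of them by functions
$$\lambda(m)=\prod_{i\le j}\lambda_{ij}^{m_im_j},\qquad\lambda_{ij}\in\bar k^*.$$

**(N3)** Composing a net with a homomorphism $\Lambda'\to\Lambda$ gives a net. A tensor product of nets over the same $p$ is a net. For a homomorphism $\pi:Y\to X$, nets of $(Y,\pi^*L)$ over $p$ are the same as nets of $(X,L)$ over $\pi p$. All three statements follow from the compatibility of canonical isomorphisms.

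**(N4)** Every net extends to $\frac12\Lambda$. Indeed, extend $p$ and choose any net over the extension. On $\Lambda$ it differs from $\nu$ by a function $\lambda$ as in (N2), and $\lambda$ extends by taking fourth roots of the $\lambda_{ij}$.

For a section $s$ of $L^j$, write $s\langle m\rangle=s(p(m))/\nu(m)^j\in\bar k$.

Say that $\gamma\in G(L)$ **shifts $\nu$ by $e$** if $\gamma\nu(m)=\nu(m+e)$ for all $m$. Evaluating on $\nu(0)$ and using (N1) shows that such elements are symmetric and commute with one another. They also satisfy
$$(\gamma^{-1}s)\langle m\rangle=s\langle m+e\rangle\qquad(s\in H^0(X,L)).\tag{2}$$

**Lemma 3.** *Let $\nu$ be a net over $p$, let $e\in\Lambda$, and put $P=p(e)$.*

*(a) If $\gamma\in G(L)$ lies above $P$, there are $c\in\bar k^*$ and a character $\chi:\Lambda\to\bar k^*$ with $\gamma\nu(m)=c\chi(m)\nu(m+e)$.*

*(b) Suppose $\ell P=0$. Applying (a) to $\ell e$ and the identity of $L$, write $\nu(m)=c\chi(m)\nu(m+\ell e)$. Then $c^2=\chi(e)^\ell$. Moreover, the element $\gamma\in G(L^\ell)$ with $\gamma(\nu(0)^\ell)=\nu(e)^\ell$ satisfies*
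$$\gamma\big(\nu(m)^\ell\big)=\chi(m)\,\nu(m+e)^\ell .$$

*Proof.* (a) Put $\varphi(m)=\gamma\nu(m)/\nu(m+e)$. View $\gamma$ as a nowhere vanishing section $u(y)\in L_{y+P}\otimes L_y^{-1}$. The relation
$$[m+m'+e]-[m+m']-[m+e]+[m]-[m'+e]+[m']+[e]-[0],$$
with $m,m',e$ regarded as independent, gives a canonical section on $X^3$. Its restriction to $X\times X\times\{P\}$ trivializes the same bundle as $u(y+y')u(y)^{-1}u(y')^{-1}u(0)$. Their ratio is constant, since $X\times X$ is complete and connected.

Evaluating at $(p(m),p(m'))$ shows that $\varphi(m+m')\varphi(0)\varphi(m)^{-1}\varphi(m')^{-1}$ is independent of $m,m'$. It equals $1$ at $m=m'=0$. So $\varphi/\varphi(0)$ is a character.

(b) We have $\nu(\ell e)=c^{-1}\nu(0)$ and $\nu(-\ell e)=c\chi(e)^{-\ell}\nu(0)$. These vectors lie over $0$, so they are equal by (N1). Hence $c^2=\chi(e)^\ell$.

The element $\gamma$ exists because $X[\ell]\subset K(L^\ell)$. Consider the relation
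$$\ell\big([m+e]-[m]-[e]\big)-\big([m+\ell e]-[m]-[\ell e]\big).$$
Since $\ell P=0$, its canonical section restricted to $X\times\{P\}$ trivializes $\tau_P^*L^\ell\otimes L^{-\ell}$ tensored with a constant line. It is therefore a constant multiple of $\gamma$. Evaluating at $p(m)$ shows that
$$\frac{\gamma(\nu(m)^\ell)}{\nu(m+e)^\ell}\cdot\frac{\nu(m+\ell e)}{\nu(m)}$$
is independent of $m$. The second factor is $(c\chi(m))^{-1}$, and the first is $1$ at $m=0$. So the first factor is $\chi(m)$. ∎

## 3. Computing with theta nets

A **theta net of dimension $d$** over $p$ is a function
$$\Theta:\Lambda\to\bar k^{Z_d},\qquad\Theta(m)=(\theta_i\langle m\rangle)_{i\in Z_d},$$
arising from a marked variety of dimension $d$ and a net over $p$. Each $\Theta(m)$ is a nonzero vector representing the projective point $p(m)$. The **seed** of $\Theta$ is the list of its values at $0$, at the $e_i$, and at the $e_i+e_j$ with $i<j$.

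We use Mumford's addition formula [M66, §2 and §3, p. 324], in the following form. Let $(X,L,\theta)$ be marked, and put $\xi(y,z)=(y+z,y-z)$. There is a basis $(\eta_\alpha)$ of $H^0(X,L^2)$, indexed by $(\mathbb Z/2n)^d$, such that
$$\xi^*(\theta_i\boxtimes\theta_j)=\sum_{\alpha+\beta=2i,\ \alpha-\beta=2j}\eta_\alpha\boxtimes\eta_\beta\tag{3}$$
under the canonical isomorphism $\xi^*(L\boxtimes L)\simeq L^2\boxtimes L^2$. This basis comes from a theta structure. Thus index shifts, and multiplications by characters of the index, are induced by elements of $G(L^2)$.

For a character $\sigma$ of $(\mathbb Z/2)^d$ and indices $\alpha\equiv\beta\pmod2$, define
$$U^\sigma_\alpha=\sum_{t\in(\mathbb Z/2)^d}\sigma(t)\,\eta_{\alpha+nt},\qquad
D^\sigma_{\alpha\beta}(v,v')=\sum_{t\in(\mathbb Z/2)^d}\sigma(t)\,v_{(\alpha+\beta+nt)/2}\,v'_{(\alpha-\beta+nt)/2}.$$
The bilinear forms $D$ determine the tensor $v\otimes v'$. Indeed, after lifting $i,j$ modulo $2n$,
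$$v_iv'_j=2^{-d}\sum_\sigma D^\sigma_{i+j,\,i-j}(v,v').\tag{4}$$

Summing (3) against $\sigma$ gives $D^\sigma_{\alpha\beta}(\theta(y+z),\theta(y-z))=U^\sigma_\alpha(y)U^\sigma_\beta(z)$. Write $D^\sigma_{\alpha\beta}[m,m']$ for $D^\sigma_{\alpha\beta}(\Theta(m),\Theta(m'))$. Extend the net by (N4). The parallelogram relation $[y+z]+[y-z]-2[y]-2[z]$ then yields
$$D^\sigma_{\alpha\beta}[m,m']=U^\sigma_\alpha\Big\langle\frac{m+m'}2\Big\rangle\,U^\sigma_\beta\Big\langle\frac{m-m'}2\Big\rangle.\tag{5}$$

**Lemma 4.** *For every $\sigma$, every $\delta\in(\mathbb Z/2)^d$ and all $m,m'\in\Lambda$, there are $\alpha\equiv\beta\equiv\delta\pmod 2$ with $D^\sigma_{\alpha\beta}[m,m']\neq0$.*

*Proof.* By (5), it suffices to show that the $U^\sigma_\alpha$ with $\alpha\equiv\delta$ have no common zero. They span the invariants of the operators
$$\eta_\alpha\longmapsto\sigma(t)(-1)^{t'\cdot(\alpha-\delta)}\eta_{\alpha+nt},\qquad t,t'\in(\mathbb Z/2)^d.$$
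Since $n$ is even, these operators form a subgroup of $G(L^2)$ isomorphic to $(\mathbb Z/2)^{2d}$. It contains no nontrivial scalar, so it maps isomorphically onto $X[2]$. By descent, $L^2=[2]^*L''$ for a bundle $L''$ such that the invariants are $[2]^*H^0(X,L'')$.

As $K(L)=X[n]$, the bundle $L$ is algebraically equivalent to $L_1^n$ for some ample $L_1$. The Néron–Severi group is torsion free, so $L''$ is algebraically equivalent to $L_1^{n/2}$, and is therefore a translate of it. Since $n/2\ge2$, it has no base point. ∎

**Lemma 5.** *Let $\Theta$ be a theta net of dimension $d$, and let $y,z,m,e\in\Lambda$.*

*(a) From $\Theta(0),\Theta(y),\Theta(z)$ one can compute $\Theta(y+z)\otimes\Theta(y-z)$ in $n^{O(d)}$ operations. This gives each factor up to a scalar, and gives it exactly if the other factor is known.*

*(b) From $\Theta(0),\Theta(y),\Theta(z),\Theta(y+z)$ one can compute, in $n^{O(d)}$ operations, a linear map $T_{y,z}$ such that for all $m$,*
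$$\Theta(m+y+z)\otimes\Theta(m)=T_{y,z}\big(\Theta(m+y)\otimes\Theta(m+z)\big).$$

*(c) From $\Theta(0),\Theta(e),\Theta(m),\Theta(m+e)$ and an integer $t\ge2$, one can compute $\Theta(m+te)$ in $n^{O(d)}\log t$ operations.*

*Proof.* Fix $\sigma$ and omit it from the notation. For $\alpha,\beta,\alpha',\beta'$ in one class modulo $2$, formula (5) gives
$$D_{\alpha\beta}[y+z,y-z]\;D_{\alpha'\beta'}[0,0]=D_{\alpha\beta'}[y,y]\;D_{\beta\alpha'}[z,z],$$
$$D_{\alpha\beta}[m+y+z,m]\;D_{\alpha'\beta'}[y,z]=D_{\alpha\beta'}[m+y,m+z]\;D_{\alpha'\beta}[y+z,0].$$
For each $\sigma$ and each class, search for $\alpha',\beta'$ that make the second factor on the left nonzero. They exist by Lemma 4. Dividing by that factor and applying (4) proves (a) and (b).

For (c), first compute $\Theta(m-e)$ by (a). Then maintain the triple $\Theta(je),\Theta((j+1)e),\Theta(m+je)$, starting at $j=0$. Three applications of (a), with differences among $0,e,m,m-e$, replace $j$ by either $2j$ or $2j+1$. ∎

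These procedures use only the listed vectors. They need no other description of the underlying abelian variety.

## 4. Summing a theta net along one period

**Lemma 6.** *Let $M$ be ample and totally symmetric on an abelian variety $Y$ of dimension $d$. Let $\Gamma\subset G(M)$ be a finite subgroup that is normalized by $\iota$ and contains no nontrivial scalar. Suppose that $|\Gamma|$ is prime to $n$ and invertible in $k$, and that $h^0(M)=n^d|\Gamma|$. Let $(s_i)$ be a standard family whose traces*
$$\theta'_i=\sum_{\gamma\in\Gamma}\gamma s_i$$
*are not all zero. Then $(X',L',\theta')$ is a marked variety, where $X'=Y/\Gamma$ and $L'=M/\Gamma$.*

*Proof.* The group $\Gamma$ acts freely on $Y$ by translations. So $M$ descends to an ample bundle $L'$ whose sections are the $\Gamma$-invariant sections of $M$, and $h^0(L')=n^d$. The involution $\iota$ descends. Since $|\Gamma|$ is odd, $Y[2]\to X'[2]$ is bijective, and $L'$ is totally symmetric.

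The elements $S_h,C_\psi$ commute with $\Gamma$, because $\omega_M$ is trivial on points of coprime orders. They therefore descend to symmetric elements above $X'[n]$, and the family $\theta'$ is standard. The shifts $S_h$ show that every $\theta'_i$ is nonzero. The $\theta'_i$ lie in distinct joint eigenspaces of the $C_\psi$, so they form a basis.

Finally, the $n^{2d}$ operators $S_hC_\psi$ are pairwise nonproportional, so they lie above distinct points of $X'[n]$. Hence $X'[n]\subset K(L')$. Both groups have order $n^{2d}$, so they are equal. ∎

**Lemma 7.** *Let $(X,L,\theta)$ be marked. Let $P\in X$ have exact order $w$, where $w$ is prime to $n$ and invertible in $k$. There is an isogeny $\pi:Y\to X$ of degree $w$ with the following property, where $M=\pi^*L$ and $H=\ker\pi$. Every $P'\in\pi^{-1}(P)$ lies in $K(M)$, has order $w$, and induces an isomorphism $\omega_M(P',\cdot):H\to\mu_w$.*

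*Proof.* The point $\phi_L(P)$ has order $w$. Let $\pi$ be the dual of the isogeny $\hat X\to\hat X/\langle\phi_L(P)\rangle$. From $\phi_M=\hat\pi\phi_L\pi$ we get
$$K(M)=\pi^{-1}\big(X[n]+\langle P\rangle\big)=Y[n]\oplus W,\qquad W=\pi^{-1}\langle P\rangle .$$
The summands have coprime orders, so the nondegenerate pairing $\omega_M$ remains nondegenerate on $W$.

The group $W$ has order $w^2$. Its subgroup $H$ has order $w$, and is isotropic because $M$ descends along $\pi$. Thus $\omega_M$ pairs $W/H\simeq\langle P\rangle$ perfectly with $H$, which gives the isomorphism. Finally, $wP'\in H$ and $\omega_M(P',wP')=1$, so $wP'=0$. ∎

**Theorem 8.** *Let $\Theta$ be a theta net of dimension $d$ on $\Lambda=\Lambda'\oplus\mathbb Ze$, over $p$. Suppose that $P=p(e)$ has exact order $w$, where $w$ is prime to $n$ and invertible in $k$. Suppose also that $\Theta(m+we)=\Theta(m)$ for all $m\in\Lambda$. Then*
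$$\Theta'(m)=\sum_{t=0}^{w-1}\Theta(m+te)\qquad(m\in\Lambda')$$
*is a theta net of dimension $d$. It lies over a homomorphism $p'$ such that $p'(m)=0$ implies $p(m)\in\langle P\rangle$.*

*Proof.* Let $(X,L,\theta)$ and $\nu$ define $\Theta$, and take $\pi,M,H$ from Lemma 7. For $\kappa\in H$, let $\tilde\kappa\in G(M)$ be the deck transformation $(y,v)\mapsto(y+\kappa,v)$ of $M=Y\times_XL$.

*Step 1: lift the net.* Lift $p$ to a homomorphism $\hat p:\Lambda\to Y(\bar k)$, and put $P'=\hat p(e)$. By (N3), $\hat\nu(m)=(\hat p(m),\nu(m))$ is a net of $(Y,M)$. The periodicity of $\Theta$ gives $\nu(m+we)=\nu(m)$. Since $wP'=0$, we also have $\hat\nu(m+we)=\hat\nu(m)$.

Let $\gamma\in G(M)$ be the element with $\gamma\hat\nu(0)=\hat\nu(e)$. By Lemma 3(a),
$$\gamma\hat\nu(m)=\chi(m)\hat\nu(m+e)$$
for a character $\chi$. Iterating gives $\gamma^w\hat\nu(m)=\chi(m)^w\chi(e)^{w(w-1)/2}\hat\nu(m)$. As $\gamma^w$ is a scalar, the character $\chi^w$ is constant, hence trivial.

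*Step 2: make $\chi$ trivial.* By Lemma 7 there is a homomorphism $\kappa:\Lambda\to H$ with $\omega_M(P',\kappa(m))=\chi(m)^{-1}$. Replace $\hat p$ by $\hat p+\kappa$. The lifted net becomes $\hat\nu_1(m)=\tilde\kappa(m)\hat\nu(m)$. The element $\gamma_1=\tilde\kappa(e)\gamma$ satisfies
$$\gamma_1\hat\nu_1(m)=\omega_M(P',\kappa(m))\;\tilde\kappa(m+e)\,\gamma\hat\nu(m)=\hat\nu_1(m+e).$$
After renaming, we may thus assume that $\gamma$ shifts $\hat\nu$ by $e$. Then $\gamma$ is symmetric and $\gamma^w=1$. The group $\Gamma=\langle\gamma\rangle$ maps isomorphically onto $\langle P'\rangle$.

*Step 3: take traces.* The map $\pi:Y[n]\to X[n]$ is bijective, so the elements $S_h,C_\psi$ of $G(L)$ pull back to symmetric elements above $Y[n]$. Hence $s_i=\pi^*\theta_i$ is a standard family. Also $h^0(M)=n^dw$.

Each $s_i$ is nonzero and is fixed by every $\tilde\kappa$. Therefore
$$\tilde\kappa(\gamma^ts_i)=\omega_M(\kappa,P')^t\,\gamma^ts_i\qquad(\kappa\in H).$$
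For $0\le t<w$ these characters of $H$ are distinct, by Lemma 7. The sections $\gamma^ts_i$ are thus linearly independent, and their sum $\theta'_i$ is nonzero. By Lemma 6, $\theta'$ marks $X'=Y/\langle P'\rangle$.

*Step 4: identify the coordinates.* Let $\pi':Y\to X'$ be the quotient map, so that $M=\pi'^*L'$. By (N3), $\hat\nu$ is a net of $(X',L')$ over $p'=\pi'\hat p$. Formula (2) gives
$$\theta'_i\langle m\rangle=\sum_{t=0}^{w-1}s_i\langle m+te\rangle=\Theta'(m)_i .$$
If $p'(m)=0$, then $\hat p(m)\in\langle P'\rangle$, and so $p(m)\in\langle P\rangle$. ∎

## 5. Proof of Theorem 1

Let $(A,L,\theta)$ be the input marked variety. Put $\Lambda_j=\mathbb Ze_0\oplus\dots\oplus\mathbb Ze_j$. Define $p:\Lambda_g\to A(\bar k)$ by $p(e_0)=x$ and $p(e_j)=P_j$ for $j\ge1$.

### The algorithm

**Step 1.** Take the input vectors as $\Theta(0),\Theta(e_0),\dots,\Theta(e_g)$. For $i<j$, compute the projective point $p(e_i+e_j)$ by Lemma 5(a), and choose a representative $\Theta(e_i+e_j)$ with entries in $k$. By (N2), after scaling the basis $\theta$, these vectors form the seed of a theta net $\Theta$ over $p$.

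**Step 2.** By Lemma 3(b), for $1\le j\le g$ we have
$$\Theta(m+\ell e_j)=c_j\chi_j(m)\Theta(m).$$
Compute $c_j$ and the $\chi_j(e_i)$ by Lemma 5(c). Put
$$Q_{00}=1,\qquad Q_{ij}=\chi_j(e_i)^{-1}\ \ (0\le i<j),\qquad Q_{jj}=\chi_j(e_j)^{(\ell-1)/2}c_j^{-1}\ \ (j\ge1),$$
and $Q(m)=\prod_{i\le j}Q_{ij}^{m_im_j}$.

**Step 3.** Using Lemma 5(c), compute the seed of
$$\Phi_g(m)=Q(m)\;\Theta(a_1m)\otimes\dots\otimes\Theta(a_rm)\qquad(m\in\Lambda_g).$$

**Step 4.** For $j=g,g-1,\dots,1$, compute the seed of
$$\Phi_{j-1}(m)=\sum_{t=0}^{w-1}\Phi_j(m+te_j)\qquad(m\in\Lambda_{j-1})\tag{6}$$
from the seed of $\Phi_j$, as follows. For each seed index $m\in\Lambda_{j-1}$, the value $\Phi_j(m+e_j)$ either belongs to the seed of $\Phi_j$ or is obtained from it by Lemma 5(b). Each further term follows from the previous two by Lemma 5(a), applied to $\Phi_j$ with $z=e_j$.

**Step 5.** Let $(j_1,\dots,j_r)\in Z_g^r$ be the first index at which $\Phi_0(0)$ is nonzero. Put $i_0=\ell^{-1}\sum_ua_uj_u\in Z_g$ and $h_u=j_u-a_ui_0$. Output the vectors
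$$\big(\Phi_0(m)_{(a_1i+h_1,\,\dots,\,a_ri+h_r)}\big)_{i\in Z_g}\qquad\text{for }m=0\text{ and }m=e_0 .$$

We must show that every $\Phi_j$ is a theta net, which justifies Step 4, and that the output is correct.

### Normalization

Let $\nu$ be the net defining $\Theta$. Let $\gamma_j\in G(L^\ell)$ be the element given by Lemma 3(b) for $e_j$. For $i,j\ge1$,
$$\gamma_i\gamma_j\big(\nu(0)^\ell\big)=\chi_i(e_j)\,\nu(e_i+e_j)^\ell .$$
On $A[\ell]$ the pairing $\omega_{L^\ell}$ is a power of the Weil pairing. Since $K$ is isotropic, $\gamma_i$ and $\gamma_j$ commute. Hence $\chi_i(e_j)=\chi_j(e_i)$.

From $c_j^2=\chi_j(e_j)^\ell$ we also obtain $Q_{jj}^2=\chi_j(e_j)^{-1}$ and $Q_{jj}^\ell=c_j^{-1}$.

Choose $\lambda_{ij}\in\bar k^*$ with $\lambda_{ij}^\ell=Q_{ij}$. These roots occur only in the proof. By (N2), $\Theta^*=\lambda\Theta$ is the theta net of a net $\nu^*$ over $p$. Writing $Q_{ji}=Q_{ij}$, we have for $j\ge1$
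$$\frac{\lambda(m+\ell e_j)}{\lambda(m)}=Q_{jj}^{\,2m_j+\ell}\prod_{i\ne j}Q_{ij}^{m_i}=\big(c_j\chi_j(m)\big)^{-1}.$$
So $\Theta^*$ and $\nu^*$ have periods $\ell e_1,\dots,\ell e_g$. Moreover $\prod_u\lambda(a_um)=\lambda(m)^\ell=Q(m)$, so
$$\Phi_g(m)=\Theta^*(a_1m)\otimes\dots\otimes\Theta^*(a_rm).\tag{7}$$

### Every $\Phi_j$ is a theta net

Put $E_j=\mathbb Ze_1\oplus\dots\oplus\mathbb Ze_j$. We prove the following by descending induction on $j$:

> $\Phi_j$ is a theta net of dimension $rg$, it is invariant under translation by $wE_j$, and it lies over a homomorphism $p_j$ with $E_j\cap\ker p_j=wE_j$.

Define $\mathbf a:A\to A^r$ by $\mathbf a(y)=(a_1y,\dots,a_ry)$. By (7) and (N3), $\Phi_g$ is a theta net of the product marked variety $A^r$, over $p_g=\mathbf a\circ p$. It is invariant under $wE_g$ because $\ell$ divides every $a_uw$. For $m\in E_g$, we have $p_g(m)=0$ exactly when $a_um\in\ell E_g$ for all $u$. This is equivalent to $m\in wE_g$, so the claim holds for $j=g$.

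Assume the claim for some $j\ge1$. Then $p_j(e_j)$ has exact order $w$, and Theorem 8 shows that $\Phi_{j-1}$ is a theta net. By (6), it is invariant under $wE_{j-1}$. Since theta coordinates give an embedding, this implies $wE_{j-1}\subset\ker p_{j-1}$.

Conversely, let $m\in E_{j-1}$ satisfy $p_{j-1}(m)=0$. Theorem 8 gives $p_j(m-te_j)=0$ for some $t$. Then $m-te_j\in wE_j$, so $m\in wE_{j-1}$. This completes the induction.

In particular $\Phi_0(0)\ne0$, so the index required in Step 5 exists.

### The output is correct

This part is the isogeny formula of [LR23], in our notation.

Apply Lemma 3(b) to the periodic net $\nu^*$. It gives elements $\gamma_j^*\in G(L^\ell)$ that shift the net $(\nu^*)^\ell$ by $e_j$. They are symmetric, they commute, and their $\ell$-th powers are trivial. Hence they generate a group $\Gamma$ that is normalized by $\iota$ and maps isomorphically onto $K$. Note that $h^0(L^\ell)=n^g|\Gamma|$.

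Identify $\mathbf a^*L^{\boxtimes r}$ with $L^\ell$ canonically. By the relation $\sum_u[a_um]-\ell[m]$, this identifies $\bigotimes_u\nu^*(a_um)$ with $\nu^*(m)^\ell$. Define
$$s_i=\mathbf a^*\big(\theta_{a_1i+h_1}\boxtimes\dots\boxtimes\theta_{a_ri+h_r}\big)\in H^0(A,L^\ell)\qquad(i\in Z_g).$$

We check that this family is standard. If $\gamma\in G(L)$ is symmetric and lies above $R\in A[n]$, then $\gamma^{a_1}\boxtimes\dots\boxtimes\gamma^{a_r}$ lies above $\mathbf a(R)$. It therefore pulls back to a symmetric element of $G(L^\ell)$ above $R$. For $\gamma=S_{h'}$, this element sends $s_i$ to $s_{i+h'}$. For $\gamma=C_\psi$, it multiplies $s_i$ by
$$\psi\Big(\sum_ua_u(a_ui+h_u)\Big)=\psi(i)^\ell,$$
since $\sum_ua_uh_u=0$. As $\psi\mapsto\psi^\ell$ permutes the characters of $Z_g$, the family is standard.

Put $\theta^B_i=\sum_{\gamma\in\Gamma}\gamma s_i$. By (2), (6), (7) and the invariance of $\Phi_g$ under $wE_g$, we have for $m\in\Lambda_0$
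$$\theta^B_i\langle m\rangle=(\ell/w)^g\;\Phi_0(m)_{(a_1i+h_1,\,\dots,\,a_ri+h_r)}.\tag{8}$$
This is nonzero for $m=0$ and $i=i_0$. By Lemma 6, $\theta^B$ marks $(B,L_B)$, where $B=A/K$ and $f^*L_B\simeq L^\ell$. The latter isomorphism says that $L_B$ represents $n$ times the induced principal polarization.

By (8), the two output vectors represent $0_B$ and $f(x)$. Neither $\Gamma$ nor $\Phi_0(0)$ depends on $x$, so runs with different points $x$ use the same marking of $B$.

### Cost

Steps 1–3 cost $n^{O(g)}\log\ell$ operations. Step 4 computes $O(g^3)$ sums of $w$ terms, and each term costs $n^{O(rg)}$ operations. Since $r\le4$ and $\log\ell=O(w)$, the total is $n^{O(g)}w$.

All computed values lie in $k$. The algorithm stores only two seeds, the last two terms, a running sum and the workspace of Lemma 5. This proves Theorem 1. ∎

## 6. Proof of Theorem 2

We use three published results.

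**Riemann's equations** [M66, §4], also recalled in [LR12]. If $4\mid n$, the image of a marked variety $X$ in projective space is the zero set of the quadrics
$$D^\sigma_{\alpha\beta}(V,V)\,D^\sigma_{\alpha'\beta'}[0,0]-D^\sigma_{\alpha\beta'}(V,V)\,D^\sigma_{\alpha'\beta}[0,0].$$
Here $V=(V_i)_{i\in Z_d}$ are the coordinates, and the four indices are congruent modulo $2$.

**Macaulay's bound** [La]. If forms of degree at most $2$ in $N$ variables have no common projective zero over $\bar k$, then their ideal contains all forms of degree $N+1$.

**Multipoint evaluation** [KU, §4]. Fix $s$ and $\varepsilon>0$. A polynomial over $\mathbb F_q$ in $s$ variables, of degree less than $b$ in each, can be evaluated at $J$ points deterministically in $O((b^s+J)^{1+\varepsilon}(\log q)^{1+o(1)})$ bit operations.

**Proposition 9.** *Fix $n$, $d$ and $\varepsilon>0$. Let $\Theta$ be a theta net of dimension $d$, and suppose that $\Theta(0),\Theta(e),\Theta(m),\Theta(m+e)$ are given and have entries in $k=\mathbb F_q$. Then $\sum_{t=0}^{w-1}\Theta(m+te)$ can be computed deterministically in*
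$$O\big(w^{\,1-\frac1{d+2}+\varepsilon}(\log q)^{1+o(1)}\big)$$
*bit operations.*

*Proof.* Put $N=n^d$ and $b=\lceil w^{1/(d+2)}\rceil$. Implied constants may depend on $n$, $d$ and $\varepsilon$. We express a sum of $b$ consecutive terms as the value of a polynomial on the affine cone over the underlying variety $X$. We then evaluate that polynomial for all blocks at once.

*Step 1: arithmetic on the cone.* Let $I\subset k[V]$ be the ideal generated by Riemann's quadrics, which are computed from $\Theta(0)$. We first find linear forms $y_0,\dots,y_d$ with no common zero on $X$.

This condition is the nonvanishing of the Chow form of $X$. That is a nonzero polynomial in the coefficients of the $y_j$, of degree at most $\deg X=d!\,n^d$ in each. Suitable coefficients therefore exist in any set of $d!\,n^d+1$ field elements. If $k$ is too small, replace it by an extension of bounded degree.

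By Macaulay's bound, a choice is suitable exactly when $I+(y_0,\dots,y_d)$ contains all forms of degree $N+1$. This is a linear algebra test of bounded size. Thus $O(1)$ field operations find the $y_j$. They also give, for each monomial $\mu$ of degree $N+1$, a congruence
$$\mu\equiv\sum_{j=0}^dy_j\,G_{\mu,j}(V)\pmod I,\qquad G_{\mu,j}\text{ a form of degree }N.\tag{9}$$

A *reduced expression* is a sum $\sum_\mu F_\mu(y_0,\dots,y_d)\,\mu$, where $\mu$ runs over the monomials in $V$ of degree at most $N$. We do not need such expressions to be unique. A homogeneous reduced expression of degree $t\ge1$ has $O(t^d)$ coefficients. Using (9) at most once for each $\mu$, its product with a variable $V_i$ can be rewritten modulo $I$ as a homogeneous reduced expression in $O(t^d)$ operations.

*Step 2: the block polynomials.* Compute $\Theta(te)$ for $t\le b$, and then the maps $T_{te,e}$ of Lemma 5(b) for $1\le t<b$. This takes $O(b)$ operations. Taking the $i$-th coordinate in the second tensor factor gives bilinear maps $B_{i,t}$ such that
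$$\Theta(z)_i\;\Theta(z+(t+1)e)=B_{i,t}\big(\Theta(z+te),\Theta(z+e)\big)\qquad(z\in\Lambda).$$

Define vectors $H_{i,t}$ of forms of degree $t$ by
$$H_{i,1}(V)=V,\qquad H_{i,t+1}(V)=B_{i,t}\big(H_{i,t}(V),V\big).$$
Suppose $\Theta(z)_i\ne0$, and put $v=\Theta(z+e)/\Theta(z)_i$. Induction on $t$ gives $\Theta(z+te)=\Theta(z)_i\,H_{i,t}(v)$. Hence
$$\sum_{t=1}^b\Theta(z+te)=\Theta(z)_i\,R_i(v),\qquad\text{where }R_i=\sum_{t=1}^bH_{i,t}.\tag{10}$$

The vector $v$ lies on the cone over $X$, so only the class of $R_i$ modulo $I$ matters. By Step 1, reduced expressions for all the $R_i$ can be computed in $\sum_{t\le b}O(t^d)=O(b^{d+1})$ operations. They consist of $O(1)$ polynomials of degree at most $b$ in the $d+1$ variables $y_j$.

*Step 3: evaluate all blocks.* Put $J=\lfloor(w-1)/b\rfloor$, and put $z_s=m+sbe$ for $0\le s<J$. Compute all the $\Theta(z_s)$ and $\Theta(z_s+e)$ by Lemma 5(c), in $O(J\log w)$ operations. For each $s$, choose $i_s$ with $\Theta(z_s)_{i_s}\ne0$, and put $v_s=\Theta(z_s+e)/\Theta(z_s)_{i_s}$.

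Evaluate the polynomials of Step 2 at the $J$ points $(y_0(v_s),\dots,y_d(v_s))$ by [KU]. With $O(J)$ further operations, (10) gives the sum of the terms with $1\le t\le Jb$. At most $b$ terms remain, and we compute them by Lemma 5(c).

The total cost is $O((b^{d+1}+w/b)^{1+\varepsilon}(\log q)^{1+o(1)})$ bit operations. Both $b^{d+1}$ and $w/b$ are $O(w^{1-1/(d+2)})$, which proves the proposition. ∎

To prove Theorem 2, run the algorithm of Section 5 and compute each sum (6) by Proposition 9 with $d=rg$. The proposition applies because every $\Phi_j$ is a theta net. For fixed $g$ and $n$ there are $O(1)$ such sums, and the rest of the algorithm takes $O(\log\ell)$ field operations. This proves Theorem 2. ∎

## References

- [BDLS] D. J. Bernstein, L. De Feo, A. Leroux, B. Smith, *Faster computation of isogenies of large prime degree*, ANTS XIV (2020); arXiv:2003.10118.
- [Br] L. Breen, *Fonctions thêta et théorème du cube*, Lecture Notes in Mathematics 980, Springer, 1983.
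- [CE] J.-M. Couveignes, T. Ezome, *Computing functions on Jacobians and their quotients*, LMS J. Comput. Math. 18 (2015).
- [CR] R. Cosset, D. Robert, *Computing (ℓ,ℓ)-isogenies in polynomial time on Jacobians of genus 2 curves*, Math. Comp. 84 (2015).
- [DL] A. Dequay, D. Lubicz, *Symmetric compatibility of theta structures, with applications to change of level and isogenies*, arXiv:2504.21058.
- [FLR] J.-C. Faugère, D. Lubicz, D. Robert, *Computing modular correspondences for abelian varieties*, J. Algebra 343 (2011).
- [KU] K. S. Kedlaya, C. Umans, *Fast polynomial factorization and modular composition*, SIAM J. Comput. 40 (2011).
- [La] D. Lazard, *Gröbner bases, Gaussian elimination and resolution of systems of algebraic equations*, EUROCAL 1983.
- [LR12] D. Lubicz, D. Robert, *Computing isogenies between abelian varieties*, Compositio Math. 148 (2012), 1483–1515; arXiv:1001.2016.
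- [LR15] D. Lubicz, D. Robert, *Computing separable isogenies in quasi-optimal time*, LMS J. Comput. Math. 18 (2015); arXiv:1402.3628.
- [LR16] D. Lubicz, D. Robert, *Arithmetic on abelian and Kummer varieties*, Finite Fields Appl. 39 (2016).
- [LR23] D. Lubicz, D. Robert, *Fast change of level and applications to isogenies*, ANTS XV; Res. Number Theory 9 (2023).
- [M66] D. Mumford, *On the equations defining abelian varieties I*, Invent. Math. 1 (1966), 287–354.
- [M70] D. Mumford, *Abelian Varieties*, Oxford University Press, 1970.
- [R22] D. Robert, *Evaluating isogenies in polylogarithmic time*, preprint, 2022.
- [R24] D. Robert, *Fast pairings via biextensions and cubical arithmetic*, IACR ePrint 2024/517.
- [St] K. E. Stange, *The Tate pairing via elliptic nets*, Pairing 2007.
- [YOOKN] R. Yoshizumi, H. Onuki, R. Ohashi, M. Kudo, K. Nuida, *Efficient theta-based algorithms for computing (ℓ,ℓ)-isogenies on Kummer surfaces for arbitrary odd ℓ*, IACR ePrint 2024/1519.
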